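\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem \ref{T:undecidable}}
\newtheorem*{thmB}{Theorem \ref{T:reduction}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Wr}{Wr}

\title{Bi-orderability of link groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{06F15, 20F10, 20F60, 57K10, 57M05}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether the group of a link in $S^3$ is bi-orderable, even among boundary links with a fixed number of components. The proof converts finitely many commutation relations in a knot group into a link, every bi-ordering of which forces the relations to hold in a subquotient.
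\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the problem of deciding which links in $S^3$ have bi-orderable groups. A \textbf{bi-ordering} of a group is a strict total ordering invariant under multiplication on both sides, and a group that has one is \textbf{bi-orderable}. The group of a link $\Lambda$ is $G(\Lambda)=\pi_1(S^3\setminus\Lambda)$. We call $\Lambda$ a \textbf{boundary link} if its components bound disjoint Seifert surfaces. Our main result is the following.

\begin{thmA}
There is an integer $k$ such that no algorithm decides, given a diagram of a $k$-component boundary link $\Lambda\subset S^3$, whether $G(\Lambda)$ is bi-orderable.
\end{thmA}

Many partial criteria are known. A fibred knot has bi-orderable group if all roots of its Alexander polynomial are positive reals \cite{PR03}, and only if at least one is \cite{CR12}; see also \cite{Ito}. Kin and Rolfsen \cite{KR18} related the problem to order-preserving braids. Cai, Clay and Rolfsen \cite{CCR} gave a sufficient condition for a braid to be order-preserving, and further conditions appear in \cite{JL,JST2}. Johnson, Scherich and Turner \cite{JST1} gave a procedure which halts on braids that are not order-preserving, and posed the problem of classifying the bi-orderable links. Theorem \ref{T:undecidable} shows that there is no effective classification. Since non-bi-orderability can always be certified, no effectively enumerable collection of checkable sufficient conditions is complete.

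The usual method of proving undecidability embeds a group with unsolvable word problem. That is impossible here, as $3$-manifold groups have solvable word, conjugacy and membership problems \cite{AFW}. Instead we make the bi-ordering itself impose relations.

\begin{thmB}
Let $J$ be a knot with longitude $\ell$, let $(w_i,w_i')$ be finitely many pairs of elements of the commutator subgroup of $G(J)$, and let $Q$ be the quotient of $G(J)$ by the relations $[w_i,w_i']=1$. One can effectively construct a boundary link $\Lambda$ with the following properties.
\begin{enumerate}
\item If $G(\Lambda)$ is bi-orderable, then $\ell\neq1$ in $Q$.
\item If $Q$ has a quotient $\Gamma$ in which $\ell$ maps to a central element $\zeta$ of infinite order, with $\Gamma/\langle\zeta\rangle$ bi-orderable, then $G(\Lambda)$ is bi-orderable.
\end{enumerate}
For fixed $J$, the number of components of $\Lambda$ depends only on the number of pairs.
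\end{thmB}

Our links are satellites with many components. The method does not settle the decision problem for knots, hyperbolic links or braids.

\subsection{Organisation of the paper}
Section \ref{S:algebra} contains the algebraic tools, and Section \ref{S:blocks} describes the pieces from which the link is assembled. In Section \ref{S:link} we build the link and prove part (1) of Theorem \ref{T:reduction}. Part (2) is proved in Section \ref{S:positive}, and Theorem \ref{T:undecidable} in Section \ref{S:undecidable}.

\section{Convex subgroups, graphs of groups and wreath products}\label{S:algebra}

We write $[g,h]=ghg^{-1}h^{-1}$. In a bi-ordered group $G$, the notation $g\ll h$ means that $|g|^n<|h|$ for all $n$.

By H\"older's theorem, a nontrivial finitely generated subgroup $H$ has a nonzero homomorphism $\xi:H\to\R$, unique up to a positive scalar, such that $\xi(h)>0$ implies $h>1$. We call it the \textbf{leading functional} of $H$. Its kernel consists of the elements $g$ such that $g\ll h$ for some $h\in H$. Its restriction to a finitely generated subgroup is a nonnegative multiple of the leading functional of that subgroup. We use the same language for a finitely generated group mapping to $G$, taking $\xi=0$ if the image is trivial.

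Given $\ell\neq1$ in $G$, set
\[
C^-=\{g\mid g\ll\ell\},\qquad C=\{g\mid \ell\not\ll g\},
\]
and let $N\supseteq C$ be the group of elements that normalise $C$ and act trivially on $C/C^-$. Then $C^-$ is normal in $N$. Order-preserving automorphisms of a subgroup of $\R$ are scalar multiplications, so
\begin{equation}\label{E:tie}
z\in C\setminus C^-\ \text{ and }\ [g,z]\in C^-\quad\Longrightarrow\quad g\in N.
\end{equation}

A subgroup $H$ of a group $G$ is \textbf{relatively convex} if $G/H$ has a $G$-invariant total ordering; see \cite{ADS}. From now on we shorten this to \textbf{convex}.

\begin{lemma}\label{L:convex}
Let $G$ be bi-orderable.
\begin{enumerate}
\item Convexity is transitive and is preserved by taking preimages.
\item Retracts of $G$ and centralisers of elements are convex.
\item If $\rho:G\to L$ is injective on $H$ and $\rho(H)$ is convex, then $H$ is convex.
\end{enumerate}
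\end{lemma}

\begin{proof}
For (1), order cosets lexicographically, or pull back their ordering. For (2), identify the cosets with the kernel of the retraction, or with a conjugacy class, and restrict a bi-ordering of $G$. For (3), note that $H$ is a retract of $\rho^{-1}(\rho(H))$.
\end{proof}

The next lemma is in the spirit of the work of Bergman \cite{Be} and Antol\'in, Dicks and \v{S}uni\'c \cite{ADS}.

\begin{lemma}\label{L:graph}
Let $G$ be the fundamental group of a graph of bi-orderable groups. Suppose that a homomorphism $\rho$ from $G$ to a bi-orderable group maps each edge group injectively onto a convex subgroup. Then $G$ is bi-orderable.
\end{lemma}

\begin{proof}
Suppose first that $G$ acts on a connected oriented graph $\Theta$, preserving a total ordering of its edges. The free group on the edges then has a $G$-invariant bi-ordering, namely the one associated with this ordered basis \cite[Section 3]{CCR}. Reading paths as words, we obtain a bi-ordering of $\pi_1(\Theta)$ invariant under $G$ and under change of base point. If $\Theta$ is a tree, we also obtain an invariant ordering of its vertices.

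Let $\mathcal T$ be the Bass--Serre tree, let $K=\ker\rho$, and let $K_1$ be generated by the vertex stabilisers $K_v$ in $K$. By hypothesis the edges of $K\backslash\mathcal T$ can be ordered invariantly. Hence $K/K_1=\pi_1(K\backslash\mathcal T)$ has a $G$-invariant bi-ordering, and $G/K_1$ is bi-orderable.

By Lemma \ref{L:convex}(3), the edge groups have convex images in $G/K_1$. So the vertices of the tree $K_1\backslash\mathcal T$ can be ordered invariantly. The group $K_1$ is the free product of one $K_v$ for each of these vertices. The kernel $K_2$ of its map to the direct sum is normal in $G$, and the lexicographic ordering of the direct sum is $G$-invariant. Thus $G/K_2$ is bi-orderable.

Finally, $K_2$ acts freely on $\mathcal T$. The first step, applied to $G\to G/K_2$, orders $K_2$ invariantly.
\end{proof}

Let $H\Wr\Z$ denote the wreath product whose base consists of all functions $\Z\to H$ with support bounded below. It is bi-orderable when $H$ is, by comparing functions at the first place where they differ. The following is a self-referential version of a construction of B.~H.~Neumann and H.~Neumann \cite{NN}.

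\begin{lemma}\label{L:weight}
Every finitely generated bi-orderable group $W$ embeds in the commutator subgroup of a finitely generated bi-orderable group which is normally generated by one element $e$ and retracts onto $\langle e\rangle\cong\Z$.
\end{lemma}

\begin{proof}
Put $\Omega_0=W$ and $\Omega_{n+1}=W\times(\Omega_n\Wr\langle p\rangle)$. Let $\Omega$ be the inverse limit, and let $\iota:\Omega\to\Omega$ place an element at coordinate $0$. Order each kernel of $\Omega_{n+1}\to\Omega_n$ lexicographically, using the preceding kernel. Give an element of $\Omega$ the sign of its first nontrivial image. This is a bi-ordering, and $\iota$ preserves it.

Let $\hat g$ be the function equal to $g$ at all nonnegative integers and trivial elsewhere, so that $[\hat g,p]=\iota(g)$. Let $g_1,\dots,g_n$ be a list consisting of generators of $W$, the element $p$, and an element $q$. Here $q$ is the function with value $p$ at $1$, value $\hat g_i$ at $2^i$, and no other nontrivial values. This defines $q$, since its image in $\Omega_{j+2}$ depends only on its image in $\Omega_j$.

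The supports of $p^{-2^i}qp^{2^i}$ and $p^{-1}qp$ meet only at $0$, so their commutator is $\iota^2(g_i)$. Thus $\Delta=\langle g_1,\dots,g_n\rangle$ satisfies $\iota^2(\Delta)\subseteq[\Delta,\Delta]$. The ascending HNN extension of $\Delta$ by $\iota^2$, with stable letter $e$, is bi-orderable. After killing $e$, the image of $\Delta$ is perfect. It is also abelian, because $\iota^2(\Delta)$ commutes with its conjugate by $p$. Hence it is trivial.
\end{proof}

\begin{lemma}\label{L:chain}
Let $\zeta\in\Gamma$ be central of infinite order, with $\Gamma/\langle\zeta\rangle$ bi-orderable. Let $\deg:\Gamma\to\Z$ be a homomorphism with $\deg\zeta=0$, and let $\deg c_0=1$. Then $\Gamma$ is a convex subgroup of a bi-orderable group $L_0$ containing an element $t_0$ such that the elements $t_0^n\zeta t_0^{-n}$ commute and, in additive notation,
\[c_0=(t_0-2+t_0^{-1})\zeta.\]
\end{lemma}

\begin{proof}
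The subgroup $H=\langle c_0,\zeta\rangle$ is convex in $\Gamma$ by Lemma \ref{L:convex}. We define groups $B_n$ with degree maps, elements $z_n\in B_n$ of degree one, and embeddings $\iota:B_n\to B_{n+1}$. Start with $B_0=\Z$, regarded as a quotient of $\Gamma$, and $z_0=c_0$. Writing $B_n'$ for the kernel of the degree, put
\[B_{n+1}=\Big(\bigoplus_{\Gamma/H}B_n'\Big)\rtimes\Gamma .\]
The action is induced from the action of $H$ on $B_n'$ in which $c_0$ acts trivially and $\zeta$ acts as conjugation by $z_n$. The degree factors through $\Gamma$. Let $\iota$ send $B_n'$ to the summand indexed by $H$, and $z_n$ to $\zeta$. Set $z_{n+1}=c_0\zeta^2\iota(\zeta)^{-1}$.

There are natural surjections $B_{n+1}\to B_n$ compatible with these data; let $B$ be the inverse limit. For $n\geq1$, the kernel of $B_{n+1}\to B_n$ is a direct sum of copies of the preceding kernel. Starting from an ordering of $\Gamma$ with $\zeta>1$, we obtain as in Lemma \ref{L:weight} a bi-ordering of $B$ preserved by $\iota$.

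The element $c_0$ commutes with $\iota(B)$, and $\zeta=\iota(c_0\zeta^2\iota(\zeta)^{-1})$. Induction on $n$ now shows that the elements $\iota^j(\zeta)$ commute in each $B_n$. Take $L_0$ to be the ascending HNN extension of $B$ by $\iota$, with stable letter $t_0$.

The subgroup $\iota(B)$ is a retract of the preimage of $\langle\zeta\rangle$ under $B\to\Gamma$, so it is convex in $B$. Extending orderings of cosets step by step, $B$ is convex in $\bigcup_n\iota^{-n}(B)$, and hence in $L_0$. Finally, $\Gamma$ is a retract of $B$.
\end{proof}

\section{Surfaces in handlebodies}\label{S:blocks}

\subsection{Blocks}
Let $D_n$ be a disc with $n$ holes and let $H_n=D_n\times[0,1]$, with base point on the vertical part of the outer boundary. Let $a_1,\dots,a_n$ be the standard loops around the holes in the top face. The meridian $x_i$ runs along the top to the $i$th hole and returns along the bottom. The bottom loops are then $\bar a_i=x_i^{-1}a_ix_i$. Removing from $\partial H_n$ a small disc beside the base point leaves a surface with free group $\langle a_i,x_i\rangle$ and boundary
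\begin{equation}\label{E:neck}
\delta=(a_1\cdots a_n)^{-1}\,\bar a_1\cdots\bar a_n .
\end{equation}

A \textbf{block} is a collection of disjoint orientable surfaces in $H_n$, each with one boundary component. Its \textbf{exterior} is the complement of their product neighbourhoods. We write $R_+$ and $R_-$ for the images in the exterior of the fundamental groups of the two sides of a surface. We use two operations.

To form a \textbf{band sum}, join each of several surfaces to the small disc on its handlebody by a strip, called its \textbf{neck}. Then attach the handlebodies to a ball along these discs, and join the necks to a central disc in the ball. The loop $\delta$ is the meridian of the neck. The groups $R_\pm$ of a summand are based at one of the two edges of its neck.

To \textbf{insert} a block along a copy of $D_n$ in the boundary of a $3$-manifold, glue the top or bottom face of $H_n$ to that copy. Inside an ambient manifold, this is done in a collar. When blocks are stacked, the bottom loops of each are the top loops of the next, and the meridians multiply from top to bottom.

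Given a homomorphism $\xi$ from the group of an exterior to an abelian group, let $\xi^\pm$ be the classes that it induces on a surface through the two sides. We will study the equation $\xi^+=\tau\xi^-$, which for $\tau=\infty$ means $\xi^-=0$.

\subsection{Trefoils}
In the free group on $\alpha,\beta,X,Y$, put
\begin{gather*}
\delta=\beta^{-1}Y\beta\, X^{-1}\alpha^{-1}X\alpha\, Y^{-1},\\
p=X\alpha,\qquad q=Y\beta X^{-1},\qquad p'=pY^{-1}\delta^{-1},\qquad q'=\delta Y\beta .
\end{gather*}
Direct substitution gives
\begin{equation}\label{E:trefoil}
p'q'=p\beta,\qquad \delta qp=q'\alpha,\qquad [p,q]=[p',q']\delta ,
\end{equation}
and therefore
\begin{equation}\label{E:comm}
[p\beta,\ \delta qp\alpha^{-1}]=[p,q]\delta^{-1},\qquad
[p'q'\beta^{-1},\ \delta^{-1}q'\alpha]=[p',q']\delta .
\end{equation}
The elements $p,q,p',q'$ form a basis, and killing $X,Y$ is equivalent to setting $p=p'$ and $q=q'$. The substitution
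\[
\alpha=a_2^{-1},\qquad\beta=a_1a_2,\qquad X=a_2^{-1}x_2x_1^{-1}a_2,\qquad Y=x_1^{-1}
\]
turns $\delta$ into \eqref{E:neck}. By the Dehn--Nielsen--Baer theorem it is realised by a homeomorphism $\partial H_2\cong\partial(T\times[0,1])$, where $T$ is a punctured torus. This extends over the handlebodies, since it matches the normal closures of the meridians. We obtain a genus one surface in $H_2$, with a neck, for which
\[R_+=\langle p,q\rangle,\qquad R_-=\langle p',q'\rangle,\]
and $p,q$ correspond to $p',q'$. Call it a \textbf{sensor}. We need two variants.

A \textbf{core} is a sensor with the second hole filled in. It lies in a solid torus, and $\alpha=1$. We place a core along a handle with top loop $c$ and meridian $x$ so that $\beta=c^{-1}$ and $x_1=x$. Then both $qp\in R_+$ and $q'\in R_-$ equal $(cx)^{-1}$, up to conjugation by powers of $c$.

A \textbf{clasp} has no neck, so $\delta=1$. It is defined by the substitution $\alpha=a_1$, $\beta=a_2$, $X=x_1$, $Y=a_2x_2a_2^{-1}$, which turns $\delta=1$ into the relation of $\pi_1(\partial H_2)$. In a clasp, $p=x_1a_1$ and $q'=a_2x_2$.

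Writing the same letters for their values, the equation $\xi^+=\tau\xi^-$ reads in all three cases
\begin{equation}\label{E:linear}
p=\tau p',\qquad q=\tau q',\qquad p'+q'=p+\beta,\qquad p+q=q'+\alpha .
\end{equation}
The determinant is $\pm(1-\tau+\tau^2)$. So for $\tau\in[0,\infty]$, the values $\alpha,\beta$ determine $\xi$. Put $\pi(\tau)=\tau/(1-\tau+\tau^2)$, which is positive except at $0$ and $\infty$. Then
\begin{equation}\label{E:values}
\begin{aligned}
&\beta=0\ \Rightarrow\ p=\pi(\tau)\alpha, &\qquad&\tau=0\ \Rightarrow\ (p',q')=(\alpha+\beta,-\alpha),\\
&\alpha=0\ \Rightarrow\ q'=\pi(\tau)\beta, &&\tau=\infty\ \Rightarrow\ (p,q)=(-\beta,\alpha+\beta).
\end{aligned}
\end{equation}

\subsection{The square knot}
View the trefoil fibre $T$ as a hexagon with opposite sides identified and a central disc removed. Up to a fractional boundary twist, its monodromy is rotation by $\pi/3$. This permutes the three arcs perpendicular to the sides.

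The fibre $P$ of the square knot is the double of $T$, minus a disc at an endpoint of one of these arcs. Its monodromy $\varphi$ is the doubled map, and $\varphi^2-\varphi+1=0$ on homology. Our convention is that in the exterior of $P$ the lower push-off $h^-$ of a path is homotopic to the upper push-off $(\varphi h)^+$.

Let $\gamma\subset P$ be the double of the chosen arc. The arcs $\gamma$, $\varphi\gamma$ and $\varphi^{-1}\gamma$ have disjoint interiors. The arc $\varphi\gamma$ leaves both ends of $\gamma$ on one side, and $\varphi^{-1}\gamma$ leaves both ends on the other. In the closed surface, the three are isotopic to the curves of a pants decomposition.

There is a simple loop $\kappa$, based on $\partial P$ on whichever side of $\gamma$ we wish, which misses $\gamma$ and crosses each of $\varphi^{\pm1}\gamma$ once. A Dehn twist along a curve parallel to $\varphi\gamma$ changes $\kappa\cdot\varphi\kappa$ by $\pm1$, so we may assume that $\kappa\cdot\varphi\kappa=0$. Thus
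\[
\mathcal L_\gamma=\langle\gamma,\varphi\gamma\rangle\qquad\text{and}\qquad \mathcal L_\kappa=\langle\kappa,\varphi\kappa\rangle
\]
are $\varphi$-invariant isotropic subgroups of the homology of the closed surface, which we identify with $H_1(P)$.

Let $\mu$ be the unknot $\gamma^+\cup\gamma^-$, pushed off $P$. Its exterior is a solid torus containing $P$, with meridian $\mu$. Add a short neck at an endpoint of $\gamma$. The top and bottom loops $w$ and $\bar w=\mu^{-1}w\mu$ encircle the upper and lower arcs of $\mu$. Call this block a \textbf{filter}. Its exterior is the exterior of $P$ with a boundary-parallel arc removed, and has group $\pi_1(P)*\langle w\rangle$.

\begin{lemma}\label{L:filter}
A filter has the following properties.
\begin{enumerate}
\item The meridian based at one edge of the neck lies in $R_+$, and the meridian based at the other edge lies in $R_-$.
\item $\kappa^-\in R_+w^{\pm1}R_+$ and $\kappa^+\in R_-\bar w^{\pm1}R_-$.
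\item Let $\eta$ be the restriction of $\xi$ to the factor $\pi_1(P)$. With suitable orientations, for $h\in H_1(P)$,
\[
\xi^+(h)=\eta(h)+(h\cdot\gamma)\xi(w),\qquad \xi^-(h)=\eta(\varphi h)+(h\cdot\gamma)\xi(w),
\]
and $\xi(\mu)=\eta(\gamma-\varphi\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A push-off differs from the corresponding loop in the exterior of $P$ by one letter $w^{\pm1}$, or $\bar w^{\pm1}$, at each crossing with $\gamma$. This gives (3). It also gives (2), because $\varphi^{\pm1}\kappa$ crosses $\gamma$ once, and the crossing can be slid along $\gamma$ to the base point.

For (1), the loop $\mu$ is homotopic to the upper push-off of $\gamma\cup\varphi\gamma$, and to the lower push-off of $\gamma\cup\varphi^{-1}\gamma$. These two loops can be pushed off $\gamma$, to opposite sides.
\end{proof}

From now on, $\kappa$ is based at the edge where $\mu\in R_-$.

\subsection{Units}
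We now describe the block that imposes a relation. In $H_3$, with top loops $c,w_1,w_2$, let $S$ be the band sum of a core along $c$ and filters along $w_1$ and $w_2$. Reflecting a filter in a vertical plane if necessary, we arrange that its loop $\kappa_i$ is based at the edge adjacent to the neck of the core.

On the upper face of the thickened surface $S$, let $D^+$ be a neighbourhood of $\kappa_1^+$, $\kappa_2^+$, a loop parallel to $c$, and arcs joining them along the necks. Define $D^-$ on the lower face in the same way. Along each of $D^\pm$, insert two blocks. Each is the band sum of
\begin{itemize}
\item a core along $c$,
\item a sensor with $a_2$ along $\kappa_1$ and $a_1$ along $\kappa_2$, and
\item a trefoil fibre in a small ball, whose only purpose is to make the genus odd.
\end{itemize}
The outer sensor has its top face pointing away from $S$. The inner sensor is its mirror image in their common face.

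The resulting block is a \textbf{unit}. It has five surfaces, whose five cores are stacked along $c$. We place all base points beside the stack of core necks, and join them by paths that cross no other necks.

\begin{lemma}\label{L:unit}
Map the group of the exterior of a unit to a bi-ordered group, and let $C^-,C,N$ be as in Section \ref{S:algebra}. Suppose that the meridians of the five core necks lie in $C^-$. Suppose also that each filter and each sensor has a side whose group lies in $C^-$, and that this is the same side of $S$ for both filters.
\begin{enumerate}
\item If $w_1\in C\setminus C^-$, then $w_2\in N$.
\item If $w_1,w_2\in N$, then $[w_1,w_2]$ and the meridians of both filters lie in $C^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Changing base paths only multiplies loops by elements of $C^-$. Let $\epsilon$ be the given side of $S$. Let $E$ be generated by the core neck meridians, the groups $R_\epsilon$ of both filters, and the groups of the two sensors on that side.

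Suppose that $E\not\subseteq C^-$. Then its leading functional vanishes on $E\cap C^-$. In particular it vanishes on $\kappa_1^\epsilon$, on $\kappa_2^\epsilon$, and on one side of each of the two sensors. By \eqref{E:linear} it vanishes on these sensors, and so on $E$. This is absurd, so $E\subseteq C^-$.

Now apply Lemma \ref{L:filter} to the copies of the two sides lying just outside the inserted blocks. The copies on side $\epsilon$ have their groups in $E$. So each filter has a based meridian in $C^-$. If $\epsilon=-$, this is the meridian at our base point, and hence $\bar w_i\in C^-w_iC^-$. In either case, the outer sensor on the side opposite to $\epsilon$ has
\[a_2\in C^-w_1^{\pm1}C^-,\qquad a_1\in C^-w_2^{\pm1}C^-.\]

One side of this sensor lies in $C^-$. The corresponding identity in \eqref{E:comm} gives
\[[\,e\,(a_1a_2)^{\pm1},\ e'a_2^{\pm1}\,]\in C^-\qquad\text{for some }e,e'\in C^-.\]
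Part (1) follows from \eqref{E:tie}. Part (2) follows by passing to $N/C^-$, since the two based meridians of a filter are conjugate by $w_i^{\pm1}$.
\end{proof}

\subsection{Whitehead patterns}
The Whitehead link group is bi-orderable \cite{KR18}. It has the two-bridge presentation
\[\langle s,t\mid[s,\omega]=1\rangle,\qquad \omega=\omega(s,t)=(tst^{-1})\,s^{-1}\,(t^{-1}st)\,s^{-1},\]
where $s,t$ are meridians and $\omega$ is the longitude commuting with $s$. We regard its exterior as the complement of a knot, the \textbf{Whitehead pattern}, in a solid torus with meridian $\omega$ and longitude $s$.

Map this group to a bi-ordered group, and suppose that $s>1$. If $t$ moves the archimedean class of $s$, then $\omega>1$. Otherwise $t$ acts on that class by a scalar $\lambda>0$, and $\lambda-2+\lambda^{-1}\geq0$, so $\omega>1$ or $\omega\ll s$. Hence the leading functional $\xi$ of any finitely generated subgroup containing $s$ and $\omega$ satisfies
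\begin{equation}\label{E:sign}
\xi(s)\xi(\omega)\geq0,\qquad\text{and}\qquad \xi(\omega)>0\ \Rightarrow\ s>1 .
\end{equation}

Take a Whitehead pattern in a solid torus with longitude $f$ and meridian $v$. The pattern has a meridian $x$ and, by the symmetry of the link, a longitude $x'=\omega(x,f)$. Replace its neighbourhood by a second Whitehead pattern, with $\omega=x$ and $s=x'x^{-1}$. Call the result the \textbf{double pattern}, and let $U$ be the group of its complement in the solid torus. Note that $U$ retracts onto $\langle f\rangle$.

\begin{lemma}\label{L:pattern}
The group $U$ is bi-orderable. Under any homomorphism from $U$ to a bi-ordered group, $v=1$ or $v\ll f$.
\end{lemma}

\begin{proof}
Let $\xi$ be the leading functional of $\langle f,x\rangle$. It kills $x'$ and $v$, and \eqref{E:sign} gives $-\xi(x)^2\geq0$. Thus $\xi(f)\neq0$ unless the image of $\langle f,x\rangle$ is trivial. This proves the second claim.

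For the first, regard $f$ as a transcendental real number with $h=f-3+f^{-1}>0$, and choose $t>0$ with $t-2+t^{-1}=1/h$. Put $\mathcal R_0=\Z[f^{\pm1},1/h]$ and $\mathcal R=\mathcal R_0[t]=\mathcal R_0\oplus\mathcal R_0t$. Sending $x$ to $1\in\mathcal R$ defines a homomorphism from $U$ to the bi-orderable group $\mathcal R\rtimes\langle f,t\rangle$. It maps the torus between the two Whitehead exteriors isomorphically onto $\Z+\Z h$. This subgroup is pure in $\Z((f))\supset\mathcal R_0$, and hence convex in $\mathcal R$. Apply Lemma \ref{L:graph}.
\end{proof}

\section{The link and the relations that it forces}\label{S:link}

Fix $J$ and the pairs $(w_i,w_i')$ as in Theorem \ref{T:reduction}.

\subsection{The construction}
A tunnel system gives a Heegaard splitting $S^3=H\cup H^*$, in which $H$ is a neighbourhood $V$ of $J$ with handles attached. Let $\ell,y$ be the longitude and a meridian on $\partial V$. Let $g_i,d_i$ be standard loops and meridians on the other handles. We may assume the following.
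\begin{enumerate}
\item[(i)] Every $g_i$ lies in the commutator subgroup of $G(J)$, and each member of each given pair is represented by its own $g_i$.
\item[(ii)] The loops $\ell$ and $g_i$ are null-homologous in $H^*$.
\item[(iii)] The group $\pi_1(H^*)$ has a basis in which one element represents $y$ in $G(J)$, and the others lie in the commutator subgroup.
\end{enumerate}
Indeed, a stabilisation adds to each handlebody a generator that is trivial in $G(J)$, and handle slides multiply it by any chosen element. This gives (i) and (iii). Twisting along discs in $H\setminus V$ then makes all linking numbers and framings of the $g_i$ zero, which gives (ii).

Drill from $V$ a small ring encircling $J$, together with a radial arc joining the ring to $\partial V$. Add both to $H^*$, obtaining a handlebody $H'$ with boundary $\Sigma$. Let $M$ be the exterior of $J\cup H'$.

The complement in $V$ of $J$ and the ring is a pair of pants times a circle. Consequently
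\begin{equation}\label{E:M}
\pi_1(M)=\langle c,s\mid[c,s]=1\rangle*\langle m\rangle*\langle g_i\rangle,\qquad
\ell=s\,c^r m,\quad y=c^{-1},\quad d_i=1 .
\end{equation}
Here $c$ is both the longitude of the ring and a meridian of $J$, the loop $m$ is the meridian of the ring, and $s$ is a longitude of $J$. The integer $r$ only fixes the framing of $s$, and is specified below.

Before the handles $g_i$ are attached, the surface relation is $c^{-1}m^{-1}cm=y\ell^{-1}y^{-1}\ell$. So we may identify $\Sigma$ with $\partial H_n$ in such a way that
\[
(a_1,x_1)=(c,m),\qquad (a_2,x_2)=(y\ell^{-1}y^{-1},\,y),\qquad (a_i,x_i)=(g_i,d_i)\quad(3\leq i\leq n).
\]
This is an identification of surfaces only. We now insert blocks along $\Sigma$. Each insertion enlarges $M$, and replaces $\Sigma$ by a parallel copy deeper inside $H'$.
\begin{enumerate}
\item[(a)] On the top face, insert a clasp along $a_1,a_2$.
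\item[(b)] Beneath it, for $i=3,\dots,n$ in turn, insert a unit along $a_1,a_2,a_i$.
\item[(c)] Beneath these, for each given pair $(g_i,g_j)$, insert a unit along $a_1,a_i,a_j$.
\item[(d)] On the bottom face, insert a clasp upside down, with top loops $\bar a_2^{-1},\bar a_1^{-1}$.
\item[(e)] In what remains of $H'$, place the band sum $S_0$ of a core along the ring and a filter along each element of the basis in (iii).
\end{enumerate}

The first hole is now encircled by a stack consisting of a clasp, a number of cores, and another clasp. Let $r$ be the number of these pieces. Let $c_j$ be the copy of $a_1$ above the $j$th piece, let $m_j$ be the meridian of that piece, and put $u_j=c_jm_j$. Then $m=m_1\cdots m_r$, and therefore
\begin{equation}\label{E:product}
\ell=s\,u_1u_2\cdots u_r,\qquad c_1=c,\qquad c_{j+1}=u_j^{-1}c_ju_j .
\end{equation}
The neck of the $j$th piece, when it is a core, has meridian $c_j^{-1}c_{j+1}$. In the two clasps we have
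\begin{equation}\label{E:clasps}
\begin{aligned}
&\text{first clasp:}&&\alpha=c,&&\beta=c^{-1}\ell^{-1}c,&&p=c^{-1}u_1c;\\
&\text{second clasp:}&&\alpha=\ell,&&\beta=\ell^{-1}c^{-1}\ell,&&q'=u_r^{-1}.
\end{aligned}
\end{equation}

All of our surfaces have odd genus. Let $A$ be the fundamental group of the complement of $J$ and all the surfaces. Let $\Lambda_0$ consist of the boundaries of the surfaces, together with a Whitehead pattern in a neighbourhood of $J$, having $\omega=c$ and longitude $s$.

To form a \textbf{decoration} of $\Lambda_0$, choose finitely many disjoint simple closed curves on parallel copies of the surfaces, and add a double pattern along each. Every decoration is a boundary link.

\subsection{What a bi-ordering forces}
The proof below begins with a version of the eigenvalue argument of \cite{CR12,Ito}, with one eigenvalue for each surface.

\begin{proposition}\label{P:forced}
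If a decoration $\Lambda$ of $\Lambda_0$ has bi-orderable group, then $\ell\neq1$ in $Q$.
\end{proposition}

\begin{proof}
Fix a bi-ordering of $G(\Lambda)$, and let $\xi$ be the leading functional of $A$. It is nonzero: the boundary of a clasp has Alexander polynomial $1-t+t^2$, so $A$ has nontrivial image in the group of that knot. We proceed in five steps.

\smallskip
\emph{Step 1: each surface $S$ satisfies $\xi^+=\tau_S\xi^-$ for some $\tau_S\in[0,\infty]$.}

Consider $S\times[0,1]$ with the decorating curves removed. By Lemma \ref{L:pattern}, the leading functional of its group kills the meridians of those curves. It therefore induces the same class on both copies of $S$. Both $\xi^+$ and $\xi^-$ are nonnegative multiples of this class.

\smallskip
\emph{Step 2: $\xi(c)\neq0$, $\xi(\ell)=0$, and every $\tau_S$ is $0$ or $\infty$.}

For a filter of $S_0$, restrict the equations of Lemma \ref{L:filter}(3) to $\mathcal L_\gamma$. Since $\varphi$ has no real eigenvalue, $\eta$ and $\xi^\pm$ vanish on $\mathcal L_\gamma$. Thus $\xi$ kills the meridians of $H^*$. By (ii), it kills every copy of $\ell$ and of the $g_i$.

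For a filter in a unit we now have $\xi(w)=0$. The sensors only add multiples of $h\cdot\kappa$ to the equations of Lemma \ref{L:filter}(3). Restricting to $\mathcal L_\kappa$ shows that $\eta$ vanishes there. By \eqref{E:linear}, $\xi$ vanishes on the sensors, and then on the whole filter. It also vanishes on the small trefoil summands.

By \eqref{E:values} and \eqref{E:product},
\[0=\xi(s)+\xi(c)\sum_S\pi(\tau_S).\]
If $\xi(c)$ were zero, then $\xi$ would vanish on the cores and clasps. It would then vanish on the last copy of $\Sigma$, and so on the filters of $S_0$. This is impossible, since $H_1(A)$ is generated by the meridians of $J$ and of the bands of the surfaces. Reversing the ordering if necessary, assume that $\xi(c)>0$. By \eqref{E:sign} we have $s>1$ and $\xi(s)\geq0$, so every $\pi(\tau_S)$ vanishes.

Each surface now has a \textbf{small side}, on which $\xi$ vanishes. By \eqref{E:values}, $\xi$ is nonzero on the other side. By Step 1, the class that it induces there is the leading functional of the small side. In particular, \eqref{E:values} shows that $u_j>1$ for $1<j<r$, and that this leading functional is nonzero on the corresponding conjugate of $u_j$.

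\smallskip
\emph{Step 3: $\ell\neq1$, and for the groups $C^-,C,N$ defined by $\ell$ we have $c\in N$ and all $u_j\in C$.}

Put $a=0$ if the small side of the first clasp is $R_+$, and $a=1$ otherwise. Put $b=0$ if the small side of the second clasp is $R_-$, and $b=1$ otherwise. Write
\[u_1=e_1\ell^a,\qquad u_r=\ell^be_r.\]
By \eqref{E:trefoil} and \eqref{E:clasps}, the element $c^{-1}e_1c$ is $p$ or $p'q'$ in the first clasp, and $e_r^{-1}$ is $q'$ or $qp$ in the second. These elements lie on the small sides. By \eqref{E:values}, the leading functionals of those sides do not vanish on them, and $e_1,e_r>1$. Thus
\[\ell=s\,e_1\,\ell^a\,u_2\cdots u_{r-1}\,\ell^b\,e_r ,\]
where every factor other than a power of $\ell$ is positive. If $a\neq b$, then a product of conjugates of positive elements is trivial. Hence $a=b$.

Let $\psi$ be the leading functional of the group generated by $\ell$ and the positive factors. Let $\sigma$ be the sum of its values on those factors. Then $(1-2a)\psi(\ell)=\sigma$, so $\sigma>0$ and $\psi(\ell)\neq0$. Therefore all the factors lie in $C$. So do the small sides of the clasps, after conjugating that of the first by $c$.

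Put
\[z_1=e_1\ell^{2a-1},\qquad z_r=e_r^{-1}\ell^{1-2a}.\]
By \eqref{E:comm}, each of $z_1,z_r$ has commutator in $[C,C]\subseteq C^-$ with some element of $Cc^{\pm1}C$. Now $\psi(z_1)=\psi(e_1)-\sigma$ and $\psi(z_r)=\sigma-\psi(e_r)$. These cannot both vanish, as $\psi(e_1)+\psi(e_r)\leq\sigma$. By \eqref{E:tie}, $c\in N$.

\smallskip
\emph{Step 4: the group of every copy of $\Sigma$ lies in $N$, and the given pairs commute modulo $C^-$.}

By Step 3 and \eqref{E:product}, all $c_j,m_j$ lie in $N$, and all core neck meridians lie in $C^-$. By \eqref{E:trefoil}, the groups of both clasps lie in $N$.

The small side of each surface lies in $C$, because its leading functional is nonzero on an element of $C$. By Step 2, this functional vanishes on the filters and sensors of the units. Their small sides therefore lie in $C^-$, and Lemma \ref{L:unit} applies to every unit.

Beneath the first clasp, $a_2$ is an $N$-conjugate of $\ell^{-1}$, so it lies in $C\setminus C^-$. Go through the units in order. For a unit in (b), Lemma \ref{L:unit}(1) shows that the current copy of $a_i$ lies in $N$. Part (2) then shows that the meridians of its filters, and hence of their necks, lie in $C^-$. Passing through the unit therefore conjugates each of $a_2,\dots,a_n$ by an element of $C^-$, and multiplies each of $x_2,\dots,x_n$ by such an element. So the induction continues, and after (b) all generators lie in $N$. For the units in (c), apply Lemma \ref{L:unit}(2).

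\smallskip
\emph{Step 5: conclusion.}

Consider the homomorphism from the group of the last copy of $\Sigma$ to $N/C^-$. It kills the curve separating the ring from $H^*$, so it induces a homomorphism on $\pi_1(\partial H)$. By Step 4, it kills every $d_i$.

By Lemma \ref{L:filter}(1), the meridian of each filter of $S_0$ is $N$-conjugate to a loop on the small side with class in $\mathcal L_\gamma$. By Step 2, this loop lies in $C^-$. So the meridians of $H^*$ are killed too, and we obtain a homomorphism $G(J)\to N/C^-$. It factors through $Q$ by Step 4. The longitude survives, because $a_2\in C\setminus C^-$.
\end{proof}

\section{Constructing bi-orderings}\label{S:positive}

Throughout this section, $\Gamma$ and $\zeta$ are as in Theorem \ref{T:reduction}(2). The group $\Gamma$ is nontrivial, finitely generated and bi-orderable, so its abelianisation is infinite. Hence there is a homomorphism $\deg:\Gamma\to\Z$ with $\deg y=1$.

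We first construct a bi-orderable quotient of $G(\Lambda_0)$. We then choose a decoration for which this quotient is enough to order the whole group.

\begin{lemma}\label{L:colour}
There are a bi-orderable group $L$, a homomorphism $\rho:G(\Lambda_0)\to L$, and a primitive class $d_S\in H^1(S;\Z)$ for each surface $S$, with the following properties.
\begin{enumerate}
\item The homomorphism $\rho$ is injective on $\langle c,s\rangle$, with convex image.
\item If $f$ is a curve on $S$ with $d_S(f)=\pm1$, then $\langle\rho(f)\rangle$ is infinite and convex.
\end{enumerate}
The classes $d_S$ are computable and do not depend on $\Gamma$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:chain} with $c_0=y\zeta^2$, and put $L=L_0\Wr\langle t\rangle$. For an abelian subgroup $E\subseteq L_0$, the functions $\Z_{\geq0}\to E$ form a $\Z[[t]]$-module $E[[t]]\subset L$. Let $E_0$ be generated by the elements $t_0^n\zeta t_0^{-n}$.

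Declare one side of each surface to be small. Choose $R_+$ for the first clasp, $R_-$ for the second, and mirror-image sides for each pair of mirror-image sensors. We define $\rho$ on $A$ so that each small side is the conjugate by $t$ of the opposite side. Each piece will have abelian image, and all neck meridians will map to $1$, so the pieces can be treated separately. The linear equations of Section \ref{S:blocks} have unique solutions over $\Z[[t]]$, since $1-t+t^2$ is invertible.

Send $\ell$ and the $g_i$ to their images in $\Gamma$, placed at coordinate $0$. Regard $c,s\in E_0[[t]]$ as unknowns, and solve \eqref{E:linear} in every core and clasp. Each $u_j$ is homologous to a loop on a small side, so it is $t$ times a $\Z[[t]]$-linear combination of $c$ and $\zeta$. The equations
\[\zeta=s+\sum_j u_j,\qquad c=(t_0-2+t_0^{-1})s\]
can therefore be solved recursively. The constant terms of $s$ and $c$ are $\zeta$ and $c_0$. The first equation gives compatibility with \eqref{E:M}. The second extends $\rho$ over the Whitehead pattern, whose meridian maps to $(t_0,t_0,\dots)$.

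In a unit, the images of $w_1,w_2$ commute and are supported at coordinate $0$. Solve the equations of Lemma \ref{L:filter}(3) in $\langle w_1,w_2\rangle[[t]]$, and then those of the sensors. The meridians of two mirror-image sensors cancel, so the sensors do not disturb the filters. As before, $\eta$ vanishes on $\mathcal L_\gamma$, so the meridians of the filters map to $1$.

It remains to treat the filters of $S_0$. By \eqref{E:values}, each clasp contributes a factor with constant term $\zeta-c_0$ to the meridian $x_2$ of $\Sigma$. On the first copy of $\Sigma$, this meridian has value $-c$. On the last copy, its constant term is therefore
\[-c_0-2(\zeta-c_0)=c_0-2\zeta,\]
which is the image of $y$ in $\Gamma$. So on the last copy of $\partial H$, coordinate $0$ of $\rho$ is the given homomorphism $G(J)\to\Gamma$. The other coordinates factor through linking number with $J$. Hence $\rho$ kills the meridians of $H^*$.

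By (iii), each basis element of $\pi_1(H^*)$ either maps into $E_0[[t]]$ or is supported at coordinate $0$. Its filter can thus be solved in an abelian module, again with trivial meridian. This defines $\rho$.

Coordinate $0$ maps $A$ into $\Gamma$. Let $d_S$ be the degree of this coordinate on the side of $S$ that is not small. It is determined by the linear equations with $t=0$ and the degrees of the inputs, and it is primitive by \eqref{E:values}.

The subgroup $\langle c_0,\zeta\rangle$ is convex in $\Gamma$, as is the subgroup generated by any element of degree one. They are therefore convex in $L_0$. Now (1) and (2) follow from Lemma \ref{L:convex}(3), applied to evaluation at $0$ on the convex subgroup of functions supported in $\Z_{\geq0}$.
\end{proof}

\begin{lemma}\label{L:A}
The group $A$ is bi-orderable, and the boundary $\lambda$ of each surface generates a convex subgroup.
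\end{lemma}

\begin{proof}
We use two consequences of Lemma \ref{L:graph}.

First, suppose that we glue a handlebody to a manifold with bi-orderable group, and remove from the handlebody a single band sum of our pieces. This amalgamates a free group along the meridian of each filter, and adds free factors. If those meridians are primitive in homology modulo torsion, then the result is bi-orderable: apply Lemma \ref{L:graph} to the abelianisation modulo torsion. This covers the exterior of a single band sum in $H_n$, by starting from a collar of $\partial H_n$.

Second, inserting a block along a planar surface $D$ forms an amalgam over $\pi_1(D)$, which retracts onto the original group. Suppose that both factors are bi-orderable, and that some homomorphism from the original group to a free group takes $\pi_1(D)$ isomorphically onto a free factor. Then the amalgam is bi-orderable.

In the exterior of the central surface of a unit, kill $w_1$, $w_2$ and the meridians of the core. This gives $\langle c\rangle*\pi_1(P)*\pi_1(P)$, in which $\pi_1(D^\pm)$ is a free factor, since $\kappa$ is simple and nonseparating. So the exterior of a unit has bi-orderable group.

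Next, killing $s$ in \eqref{E:M} gives a free group. The loops used in each of (a)--(d) map to part of a basis, so these insertions preserve bi-orderability. Finally, the meridians of $H'$ are primitive in homology by Alexander duality, so (e) does too.

Each surface $S$ is a clasp or contains a core. Linking with the two bands of this piece defines a homomorphism $\pi_1(S^3\setminus S)\to\Z^2$. On either side of $S$, it is an isomorphism on the homology of that piece and zero on the other summands. Since $H^2(S^3\setminus S)=0$, it lifts to the integral Heisenberg group, where $\lambda$ maps to a generator of the centre. Apply Lemma \ref{L:convex}(3).
\end{proof}

We now choose the decorating curves. Write a surface $S$ of genus $g$ as the double of a planar surface with boundary curves $f_0,\dots,f_g$, with a disc removed from one half. For $1\leq i\leq g$, let $f_i^*$ be the double of an arc from $f_i$ to $f_0$, these arcs being disjoint.

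Since $g$ is odd, some primitive class takes the values $\pm1$ on all these curves. Homeomorphisms of $S$ act transitively on primitive classes, so we may assume that this class is $d_S$. In a product neighbourhood $S\times[-3,3]$, place
\[f_1,\dots,f_g\ \text{ at levels }\pm2,\qquad f_1^*,\dots,f_g^*\ \text{ at levels }\pm1,\qquad f_0,\dots,f_g\ \text{ at level }0.\]
Let $\Pi$ be the group of the link formed by $J$, the boundaries of the surfaces, and all these curves. The use of centraliser extensions in the next proof goes back to Baumslag \cite{Ba}.

\begin{lemma}\label{L:Pi}
The group $\Pi$ is bi-orderable.
\end{lemma}

\begin{proof}
Adding to a manifold a collar with a simple closed curve removed adjoins a letter commuting with that curve. A loop on the far side of the collar picks up this letter at each crossing with the curve.

Let $A_1$ be obtained from $A$ by adding the levels $\pm2$ for all surfaces. It is bi-orderable by Lemmas \ref{L:graph}, \ref{L:colour} and \ref{L:A}. Let $\chi:A_1\to\Z$ kill $A$ and send each new letter to $1$, and put $K=\ker\chi$.

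Adding the levels $\pm1$ gives a group $A_2$, with new letters $z_i^\pm$ commuting with the copies of $f_i^*$. Here $i$ ranges over the indices for all surfaces. These copies have $\chi=\pm1$. So if we put $\chi(z_i^\pm)=0$, then
\[A_2=\big(K*\langle z_i^\pm\rangle\big)\rtimes\Z,\]
and a generator of $\Z$, chosen in $A_1$, conjugates each $z_i^\pm$ by an element of $K$.

The group $\Pi$ is a multiple HNN extension of $A_2$. Its edge groups are the groups of the two halves of each surface at level $0$. Each half has a basis consisting of loops dual to the curves $f_i^*$, together with $\lambda$ for the half containing $\partial S$. On the side $\pm$, the $i$th loop represents $k\,z_i^\pm k'$ with $k,k'\in A_1$ and $\chi(kk')=0$. Since $z_i^\pm$ commutes with $f_i^*$, we may take $k,k'\in K$. The loop $\lambda$ represents the same element on both sides.

Let $F$ be free on letters $z_{i,n}$ with $n\in\Z$, where $z_{i,0}=z_i^-$ and $z_{i,1}=z_i^+$. Each edge isomorphism extends to an automorphism of $K*F$ which fixes $K$ and sends every $z_{i,n}$ into $Kz_{i,n+1}K$. Extend the action of $\Z$ by fixing the new letters. Let $\Psi$ be the free group on these automorphisms. We obtain a homomorphism
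\[\Pi\longrightarrow(K*F)\rtimes\Psi\]
which is injective on $A_2$.

The target acts on the Bass--Serre tree of $K*F$, regarded as an HNN extension of $K$ over trivial groups. The vertex stabiliser $K\rtimes\Psi$ is bi-orderable, because $\Psi$ acts on $K$ through conjugations in $A_1$. The quotient $F\rtimes\Psi$ is bi-orderable, because $\Psi$ shifts an ordered basis. The edge stabilisers inject into this quotient, with images conjugate to the kernel of the shift $\Psi\to\Z$, which is convex. So the target is bi-orderable by Lemma \ref{L:graph}.

Each edge group of $\Pi$ has image $E$ or $\langle\lambda\rangle*E$, where $K*E$ is a free factor of $K*F$. The first is a retract. The second is a retract of the preimage of $\langle\lambda\rangle$ under $K*E\to K$, and $\langle\lambda\rangle$ is convex in $K$ by Lemmas \ref{L:A} and \ref{L:convex}. So all these images are convex, and Lemma \ref{L:graph} applies once more.
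\end{proof}

\begin{theorem}\label{T:reduction}
Let $J$ be a knot with longitude $\ell$, let $(w_i,w_i')$ be finitely many pairs of elements of the commutator subgroup of $G(J)$, and let $Q$ be the quotient of $G(J)$ by the relations $[w_i,w_i']=1$. One can effectively construct a boundary link $\Lambda$ with the following properties.
\begin{enumerate}
\item If $G(\Lambda)$ is bi-orderable, then $\ell\neq1$ in $Q$.
\item If $Q$ has a quotient $\Gamma$ in which $\ell$ maps to a central element $\zeta$ of infinite order, with $\Gamma/\langle\zeta\rangle$ bi-orderable, then $G(\Lambda)$ is bi-orderable.
\end{enumerate}
For fixed $J$, the number of components of $\Lambda$ depends only on the number of pairs.
\end{theorem}

\begin{proof}
Replace each curve $f$ chosen above by two parallel copies. Decorate one copy with the double pattern and the other with its mirror image, so that the meridians $v$ are oppositely oriented. This is $\Lambda$.

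The construction does not involve $\Gamma$. It consists of stabilisations, handle slides, twists, insertions of fixed blocks and integral linear algebra, so it is effective. The number of components is determined by the Heegaard genus and the number of pairs. Part (1) is Proposition \ref{P:forced}.

For (2), let $\Pi'$ be the analogue of $\Pi$ with every curve $f$ doubled. It is obtained from $\Pi$ by adjoining, for each $f$, a letter commuting with $f$. This letter is the meridian of one of the two copies. The group $\Pi'$ is bi-orderable by Lemmas \ref{L:graph}, \ref{L:colour} and \ref{L:Pi}. The group $G(\Lambda)$ is obtained from $\Pi'$ by amalgamating, along tori, a Whitehead link group and copies of $U$. All these vertex groups are bi-orderable.

Form $L^+$ from $L$ by amalgamating one copy of $U$ along $\langle\rho(f)\rangle$ for each $f$. It retracts onto $L$, so it is bi-orderable by Lemma \ref{L:graph}. Map $\Pi$ to $L$ by $\rho$, and map both patterns belonging to $f$ identically to the corresponding copy of $U$. The meridians of the two parallel curves go to $v$ and $v^{-1}$, so this defines a homomorphism $G(\Lambda)\to L^+$.

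This homomorphism is injective on every edge group. The image of $\langle c,s\rangle$ is convex by Lemmas \ref{L:colour}(1) and \ref{L:convex}(3). The element $v$ is not conjugate into $\langle f\rangle$, so its centraliser in $L^+$ equals its centraliser in $U$. That is $\langle f,v\rangle$, because the Whitehead link is hyperbolic. Hence these images are convex too, and $G(\Lambda)$ is bi-orderable by Lemma \ref{L:graph}.
\end{proof}

\section{Undecidability}\label{S:undecidable}

We use two published results.
\begin{itemize}
\item There is a finitely presented bi-orderable group $W$ with unsolvable word problem (Bludov and Glass \cite{BG}).
\item If a finitely generated group is normally generated by an element $e$, then it is the image of a knot group under a homomorphism taking a meridian to $e$ (Gonz\'alez-Acu\~na \cite{GA}, Johnson \cite{Jo}).
\end{itemize}

\begin{theorem}\label{T:undecidable}
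There is an integer $k$ such that no algorithm decides, given a diagram of a $k$-component boundary link $\Lambda\subset S^3$, whether $G(\Lambda)$ is bi-orderable.
\end{theorem}

\begin{proof}
Embed $W$ in a group $\Gamma_1$ with normal generator $e$, as in Lemma \ref{L:weight}. Choose a knot $J_0$ and a surjection $G(J_0)\to\Gamma_1$ taking a meridian to $e$.

Let $J$ be the connected sum of $J_0$, its reversed mirror image, and the figure-eight knot. Write $h'$ for the mirror copy of $h\in G(J_0)$. The longitude of $J$ is
\[\ell=\Big(\prod_i[h_{2i-1},h_{2i}]\Big)\Big(\prod_i[h'_{2i-1},h'_{2i}]\Big)^{-1}[a,b],\]
where the $h_i$ are curves on a Seifert surface for $J_0$, and $a,b$ generate the fibre group of the figure-eight knot.

Let $e$ act by the figure-eight monodromy on the Heisenberg quotient of $\langle a,b\rangle$. This action fixes $\zeta=[a,b]$. Induce it to an action of $\Gamma_1$ on a direct sum of Heisenberg groups indexed by $\Gamma_1/\langle e\rangle$. Identify all their centres with $\langle\zeta\rangle$, and let $\Gamma$ be the semidirect product of the result with $\Gamma_1$. Then $\zeta$ is central of infinite order, and
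\[\Gamma/\langle\zeta\rangle=\Big(\bigoplus_{\Gamma_1/\langle e\rangle}\Z^2\Big)\rtimes\Gamma_1\]
is bi-orderable, since $\langle e\rangle$ is convex and the monodromy has positive eigenvalues. Mapping $h$ and $h'$ to the same element defines a surjection $G(J)\to\Gamma$ which takes $\ell$ to $\zeta$.

Lift the generators of $W$ to the commutator subgroup of $G(J_0)$. Let $\Phi$ be generated by these lifts, the $h_i$, the $h_i'$, and $a,b$. Given a word $\varepsilon$ in the generators of $W$, written in the lifts, consider the following pairs:
\begin{itemize}
\item all $(x,g)$, where $g$ is one of the listed generators of $\Phi$, and $x$ is either a defining relator of $W$ written in the lifts, or one of the elements $h_i^{-1}h_i'$;
\item the pair $(a,\varepsilon b\varepsilon^{-1})$.
\end{itemize}
Theorem \ref{T:reduction} produces a boundary link $\Lambda_\varepsilon$. Its number $k$ of components does not depend on $\varepsilon$.

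Suppose that $\varepsilon\neq1$ in $W$. Then $\varepsilon\notin\langle e\rangle$, so $a$ and $\varepsilon b\varepsilon^{-1}$ lie in different Heisenberg factors and commute in $\Gamma$. The elements $x$ are trivial in $\Gamma$. Thus $\Gamma$ is a quotient of $Q$, and $G(\Lambda_\varepsilon)$ is bi-orderable.

Suppose instead that $\varepsilon=1$ in $W$. In the image of $\Phi$ in $Q$, the elements $x$ are central, and hence so is $\varepsilon$. The last pair then gives $[a,b]=1$. Each $h_i'$ differs from $h_i$ by a central element, so the first two factors of $\ell$ cancel. Thus $\ell=1$ in $Q$, and $G(\Lambda_\varepsilon)$ is not bi-orderable.

An algorithm deciding bi-orderability for the links $\Lambda_\varepsilon$ would therefore solve the word problem in $W$.
\end{proof}

\begin{corollary}
The diagrams of links with bi-orderable group do not form a recursively enumerable set. If ZFC is consistent, then some link group is bi-orderable but cannot be proved to be so in ZFC.
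\end{corollary}

\begin{proof}
By compactness, a group fails to be bi-orderable exactly when it has finitely many nontrivial elements such that, for every choice of signs, some nonempty product of conjugates of the signed elements is trivial. The word problem is uniformly solvable in link groups \cite{AFW}, so such certificates can be enumerated. If the bi-orderable links could be enumerated too, we would contradict Theorem \ref{T:undecidable}.

ZFC verifies each certificate. So if it is consistent, it proves bi-orderability only for links that have this property. The links for which it does so form a recursively enumerable set, which must therefore omit some bi-orderable link.
\end{proof}

\end{document}
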